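\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=27mm]{geometry}
\usepackage{amssymb,mathtools}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\Z}{\mathcal Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\cR}{\mathcal R}
\newcommand{\Tm}{T_{\max}}
\newcommand{\jy}{\langle y\rangle}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\allowdisplaybreaks[2]
\title[Sharp lifespan for quadratic Schr\"odinger equations]{Sharp lifespan and small-data blow-up for quadratic Schr\"odinger equations in two dimensions}
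\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35Q55, 35B44, 35B40}
\keywords{Quadratic Schr\"odinger equation, lifespan, small-data blow-up, normal form, complex time}

\begin{document}

\begin{abstract}
We consider $(i\partial_t+\Delta)u=\lambda_1u^2+\lambda_2\overline u^{\,2}$ on $\R^2$ with data of size $\varepsilon$ in a weighted $H^2$ space. Such solutions are known to exist up to time $\exp(c/\varepsilon)$. For the nonlinearity $u^2$ we prove that arbitrarily small data can blow up in finite time, and that the shortest lifespan is comparable to $\varepsilon^{2\log(4/3)}\exp(c_*/\varepsilon)$ with an explicit $c_*$. Every small datum with nonzero mean blows up after multiplication by a suitable constant phase, while all phases outside an arc of length $O(\varepsilon)$ give global solutions that scatter. For general coefficients we find the optimal constant in the almost global estimate, and we prove global existence for an explicit class of data when $|\lambda_2|<|\lambda_1|$.
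\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns small solutions of
\begin{equation}\label{eq:pde}
\begin{cases}
(i\partial_t+\Delta)u=\lambda_1u^2+\lambda_2\overline u^{\,2},&(t,x)\in[1,\infty)\times\R^2,\\
u(1,x)=u_1(x),
\end{cases}
\end{equation}
with $\lambda_1,\lambda_2\in\CC$. The quadratic power is critical in the plane: if $u$ decays like a free wave, then $\int\|u(t)\|_\infty\,dt$ diverges logarithmically.

Germain--Masmoudi--Shatah \cite{GMS} proved small-data global existence when the nonlinearity is weakened by a derivative at low frequencies. Solutions with prescribed behavior at infinity were constructed in \cite{MTT,ST}. For the Cauchy problem \eqref{eq:pde} itself, the best result known to us is due to Liu \cite{Liu}: data of size $\varepsilon$ give solutions that exist and decay like $t^{-1}$ up to time $\exp(c/\varepsilon)$. The analogue for cubic equations on the line is due to Murphy--Pusateri \cite{MP}, who also proved norm growth for the nonlinearity $i|u|^2u$. For non-gauge-invariant cubic equations on the line, Hayashi--Naumkin obtained global solutions with logarithmic corrections under conditions on the data; see, e.g., \cite{HN02,HN15}.

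These results leave open whether a small solution of \eqref{eq:pde} can become singular. Small-data blow-up is known for the nonlinearity $|u|^p$ \cite{IW}, for gauge-invariant amplification \cite{Kita}, and for certain systems \cite{OS}. For the nonlinearity $u^2$, nonconstant blow-up solutions were found on the torus by Jaquette \cite{Jaq}, and on an interval, with a constant forcing term, by Fiedler--Stuke \cite{FS}. In those two settings there is no dispersive decay.

We show that small localized solutions of \eqref{eq:pde} do blow up when $\lambda_2=0\ne\lambda_1$, and we determine the shortest lifespan up to a constant factor. For all coefficients, we show that small solutions are governed by an ordinary differential equation for $\int u\,dx$.

\subsection{Main results}

We use the spaces of \cite{Liu}, with norms
\[
\|g\|_{\Sigma^2}=\|g\|_{H^2}+\||x|^2g\|_2,\qquad
\|g\|_{\Z}=\sum_{k\ge0}2^k\|\chi_kg\|_2 .
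\]
Here $\{\chi_k\}$ is a standard smooth dyadic partition of unity, with $\chi_0$ supported in $|x|\le2$ and $\chi_k$ in $2^{k-1}\le|x|\le2^{k+1}$. For $u_1\in\Sigma^2$, let $[1,\Tm(u_1))$ be the maximal interval of existence. If $\Tm<\infty$, then $\|u(t)\|_{H^2}\to\infty$ and $\|u(t)\|_\infty$ is unbounded as $t\to\Tm$. Put $f(t)=e^{-it\Delta}u(t)$ and
\[
\cN(t)=\|u(t)\|_{H^2}+\|f(t)\|_{\Z}+t\|u(t)\|_\infty+\|\widehat f(t)\|_\infty .
\]
Liu's theorem states that $\cN(t)\le C\varepsilon$ on $[1,e^{c/\varepsilon}]$ when $\varepsilon=\|u_1\|_{\Sigma^2}$ is small. We say that a global solution \emph{scatters} if $f(t)$ converges in $H^2$ as $t\to\infty$. Throughout the paper,
\[
\beta=2\log\tfrac43 .
\]

\begin{theorem}[Blow-up and sharp lifespan]\label{thm:main}
Let $\lambda_1\ne0$ and $\lambda_2=0$. Let $\varphi\in\Sigma^2$ have nonzero integral, and write
\[
-\frac{\lambda_1}{8\pi}\int_{\R^2}\varphi\,dx=\kappa e^{-i\theta_0},\qquad\kappa>0 .
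\]
There are $C,\varepsilon_0>0$ such that the following hold for $0<\varepsilon\le\varepsilon_0$.
\begin{enumerate}
\item[(i)] Some datum $\varepsilon e^{i\theta}\varphi$ blows up in finite time, and
\[
C^{-1}\varepsilon^{\beta}\exp\Big(\frac1{\kappa\varepsilon}\Big)
\le\min_{\theta\in\R}\Tm(\varepsilon e^{i\theta}\varphi)
\le C\varepsilon^{\beta}\exp\Big(\frac1{\kappa\varepsilon}\Big).
\]
\item[(ii)] If $C\varepsilon\le|\theta-\theta_0|\le\pi$, then the solution with datum $\varepsilon e^{i\theta}\varphi$ is global and scatters. Moreover, $t\|u(t)\|_\infty$ is bounded and $(\log t)\int u(t)\,dx\to8\pi/\lambda_1$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:ball}
Let $\lambda_1\ne0$, $\lambda_2=0$, and $\kappa_*=\frac{|\lambda_1|}{8\pi}\sup\{|\int\varphi\,dx|:\|\varphi\|_{\Sigma^2}\le1\}$. For small $\varepsilon$, up to multiplicative constants,
\[
\inf_{\|u_1\|_{\Sigma^2}\le\varepsilon}\Tm(u_1)\approx\varepsilon^{\beta}\exp\Big(\frac1{\kappa_*\varepsilon}\Big).
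\]
\end{corollary}

For general coefficients and $\varphi\in\Sigma^2$, let $[0,s_*)$ be the maximal interval of existence for
\begin{equation}\label{eq:ode}
\frac{da}{ds}=Q(a):=\frac i2\big(\lambda_2\overline a^{\,2}-\lambda_1a^2\big),\qquad a(0)=\frac1{4\pi i}\int_{\R^2}\varphi\,dx .
\end{equation}

\begin{theorem}[General coefficients]\label{thm:general}
Let $\lambda_1,\lambda_2\in\CC$. Each of the following holds for sufficiently small $\varepsilon$, with constants independent of $\varepsilon$.
\begin{enumerate}
\item[(i)] If $\|u_1\|_{\Sigma^2}\le\varepsilon$, then the solution exists and satisfies $\cN(t)\le C\varepsilon$ for
\[
1\le t\le\exp\Big(\frac{c}{|\int u_1\,dx|+\varepsilon^2}\Big).
\]
Here $c$, $C$ and the smallness threshold depend only on $\lambda_1,\lambda_2$.
\item[(ii)] Let $u_1=\varepsilon\varphi$ and $0<s<s_*$. Then the solution exists and satisfies $\cN(t)\le C\varepsilon$ on $[1,e^{s/\varepsilon}]$. At $t=e^{s/\varepsilon}$ we have $\varepsilon^{-1}t\,u(t,0)\to a(s)$ as $\varepsilon\to0$.
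\item[(iii)] Let $u_1=\varepsilon\varphi$. If $|\lambda_2|<|\lambda_1|$, $\int\varphi\,dx\ne0$ and $s_*=\infty$, then the solution is global, scatters, and satisfies $\sup_{t\ge1}\cN(t)\le C\varepsilon$. For these coefficients, $s_*=\infty$ whenever $\Rea(\lambda_1\int\varphi\,dx)\ge0$.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:optimal}
If $s_*<\infty$, then $|a(s)|\to\infty$ as $s\to s_*$. By (ii), no bound $\cN\le C\varepsilon$ can then hold on $[1,e^{s_*/\varepsilon}]$, so the range $s<s_*$ is optimal. Furthermore, \eqref{eq:ode} has unbounded solutions for every $(\lambda_1,\lambda_2)\ne(0,0)$; see Subsection~\ref{subsec:general}. Hence, for every nonzero pair of coefficients, Liu's estimate fails on $[1,T_\varepsilon]$ if $\varepsilon\log T_\varepsilon\to\infty$. When $\lambda_2\ne0$ we prove only this failure of the estimate. We do not know whether small solutions then become singular.
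\end{remark}

\begin{remark}
The lifespan $\exp(c/\varepsilon^2)$ that (i) gives for data with zero mean is also sharp when $\lambda_2=0\neq\lambda_1$; see Appendix~\ref{app:zero}.
\end{remark}

\subsection{Outline of the proof and key estimates}

Set $\tau=\log t$ and
\begin{equation}\label{eq:m}
m(\tau)=\frac1{4\pi i}\int_{\R^2}u(t,x)\,dx .
\end{equation}
In self-similar variables, the linear flow conserves $m$ and contracts the rest of the solution in a suitable local norm. One therefore expects $m'\approx Q(m)$. This picture is familiar for marginal parabolic equations \cite{BKL}, and the zero frequency plays a related role in \cite{HN02,HN15}.

The difficulty is that the nonlinearity carries factors $e^{ij|y|^2/4}$, whose derivatives grow. We remove them by a normal form in the sense of Shatah \cite{Shatah}, which we construct from the resolvent of a harmonic oscillator. This controls the solution for as long as $|m|$ stays below a fixed constant, with no restriction on time. For the equation $\partial_tu=i\Delta u+2u^2$ we compute one more order, $m'\approx m^2+\beta m^3$, and deduce that
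\[
\frac1{m(\tau)}+\beta\log|m(\tau)|+\tau
\]
is conserved up to a bounded error.

This analysis stops while the rescaled solution is still small, so blow-up needs a different idea. When $\lambda_2=0$, solutions depend holomorphically on the data. Consider a family with a complex parameter $\zeta$ which is small for $|\zeta|\le1$ and exists, with no quantitative bound, for $|\zeta|\le R$. The small solutions extend to complex $t$ and $x$; complex time was used for the quadratic heat equation by Masuda \cite{Masuda}, see also \cite{FS}. As in the theory of separately analytic functions \cite{Siciak}, the extension persists for $|\zeta|<R^\vartheta$, with a fixed $\vartheta>0$. On the other hand, Cauchy's inequalities give a universal interior bound for holomorphic solutions of $2u^2=\partial_tu-i\Delta u$, in the spirit of Clunie's lemma \cite{Hayman}. By the Schwarz lemma, the family is then almost constant on $|\zeta|\le1$ if $R$ is large. The equation for $m$ provides families that are not almost constant, so one of their members blows up.

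\subsection{Organization of the paper}

Section~\ref{sec:tools} introduces the self-similar variables and the linear estimates. The normal form is constructed in Section~\ref{sec:normal}. Section~\ref{sec:reduction} states three analytic lemmas and derives the main results from them. These lemmas are proved in Sections~\ref{sec:mean} and~\ref{sec:complex}. Appendix~\ref{app:zero} treats data with zero mean.

\section{Notation and useful lemmas}\label{sec:tools}

Unless stated otherwise, implicit constants depend only on $\lambda_1,\lambda_2$. The Fourier transform is unitary, and
\[
\jy=(1+|y|^2)^{1/2},\qquad\rho=\jy^{-2},\qquad E^\nu=e^{i\nu|y|^2/4},\qquad E=E^1 .
\]

\subsection{Local theory and self-similar variables}

The $\Sigma^2$ norm controls $\|\jy\nabla g\|_2$, so multiplication by $E^\nu$ is bounded on $\Sigma^2$. For $c>0$, the operator $-\Delta+c|y|^2$ is self-adjoint on its maximal domain in $L^2$, and this domain is $\Sigma^2$.

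The group $e^{it\Delta}$ is strongly continuous on $\Sigma^2$, and $\|gh\|_{\Sigma^2}\lesssim\|g\|_\infty\|h\|_{\Sigma^2}+\|h\|_\infty\|g\|_{\Sigma^2}$. Picard iteration and Gronwall's inequality therefore give the following standard facts; see \cite{Caz}. There is a unique maximal solution in $C([1,\Tm);\Sigma^2)\cap C^1([1,\Tm);L^2)$. If $\Tm<\infty$, then $\int_1^{\Tm}\|u\|_\infty\,dt=\infty$. The set of data with $\Tm>T$ is open. On this set the solution map into $C([1,T];\Sigma^2)$ is continuous, and it is holomorphic if $\lambda_2=0$.

Define $v$ by
\[
u(t)=\cT_tv(\tau),\qquad\cT_tg(x)=t^{-1}(Eg)(x/\sqrt t),\qquad\tau=\log t .
\]
Then $\|v\|_\infty=t\|u\|_\infty$. For any $g=g(\tau,y)$, a direct computation gives
\begin{equation}\label{eq:L}
(\partial_t-i\Delta)\cT_tg=t^{-1}\cT_t\cL g,\qquad\cL=\partial_\tau+\tfrac12y\cdot\nabla-i\Delta .
\end{equation}
Thus $v\in C_\tau\Sigma^2\cap C^1_\tau L^2$ solves the autonomous equation
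\begin{equation}\label{eq:v}
\cL v=-i\lambda_1Ev^2-i\lambda_2E^{-3}\overline v^{\,2}.
\end{equation}
For $t,R\ge1$ we have
\begin{gather}
\|\cT_tg\|_2=t^{-1/2}\|g\|_2,\qquad
\|\cT_tg\|_{H^2}\lesssim t^{-1/2}\|g\|_2+t^{-3/2}\|g\|_{\Sigma^2},\label{eq:TH}\\
\|e^{-it\Delta}\cT_tg\|_{\Z}\lesssim R\|g\|_2+R^{-1}\|\Delta g\|_2 .\label{eq:TZ}
\end{gather}
The first line follows by scaling. For the second, the identity $(x+2it\nabla)\cT_t=2i\sqrt t\,\cT_t\nabla$ gives $\||x|^2e^{-it\Delta}\cT_tg\|_2=4\sqrt t\,\|\Delta g\|_2$. We then take $L=R\sqrt t$ in the inequality $\|h\|_\Z\lesssim L\|h\|_2+L^{-1}\||x|^2h\|_2$ of \cite[Lemma~2.1]{Liu}, which is obtained by splitting the sum at $2^k=L$. Note also that $\|\widehat h\|_\infty\lesssim\|h\|_1\lesssim\|h\|_\Z$.

\subsection{A local norm and Fresnel averages}

The norm
\[
\|F\|_W=\|\nabla^2F\|_2+\|\rho^{1/2}\nabla F\|_2+\|\rho F\|_2
\]
is finite on constants and is bounded by a multiple of the $H^2$ norm. By Leibniz's rule,
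\begin{equation}\label{eq:W}
\begin{gathered}
\|\rho F\|_{H^2}+\|y\cdot\nabla(\rho F)\|_2+\|\rho^2F\|_{\Sigma^2}\lesssim\|F\|_W,\\
\|\rho F\|_{\Sigma^2}\lesssim\|F\|_W+\|F\|_2,\qquad
\|\cL(\rho F)\|_2\lesssim\|F\|_W+\|\cL F\|_2 .
\end{gathered}
\end{equation}
For real $\nu\ne0$ and $F\in\Sigma^2$, put
\[
\ell_\nu(F)=\frac{\nu}{4\pi i}\int E^\nu F\,dy=(e^{i\Delta/\nu}F)(0).
\]
We extend $\ell_\nu$ linearly to $\Sigma^2+\CC$ by $\ell_\nu(1)=1$. Then $m=\ell_1(v)$, and
\begin{equation}\label{eq:shift}
\ell_\nu(E^jF)=\frac{\nu}{\nu+j}\,\ell_{\nu+j}(F)\qquad(F\in\Sigma^2,\ \nu+j\ne0).
\end{equation}

\begin{lemma}[Fresnel averages]\label{lem:fresnel}
For $1\le|\nu|,|\nu'|\le5$ and $F,G\in\Sigma^2+\CC$,
\begin{gather*}
|\ell_\nu(F)|\lesssim\|F\|_W,\qquad|\ell_\nu(FG)|\lesssim\|F\|_W\|G\|_W,\\
|\ell_\nu(F)-\ell_{\nu'}(F)|\lesssim|\nu-\nu'|^{1/4}\|F\|_W .
\end{gather*}
\end{lemma}

\begin{proof}
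The operator $D=\rho(1+\frac2{i\nu}y\cdot\nabla)$ fixes $E^\nu$. Hence $\ell_\nu(F)=\frac\nu{4\pi i}\int E^\nu(D^t)^2F$ for $F\in\Sigma^2$, and
\[
|(D^t)^2F|\lesssim\rho\big(\rho|F|+\rho^{1/2}|\nabla F|+|\nabla^2F|\big).
\]
The formula also holds for $F=1$, since $e^{-\eta|y|^2}\to1$ in $W$ and $\ell_\nu(e^{-\eta|y|^2})\to1$ as $\eta\downarrow0$. The first two bounds now follow from Leibniz's rule and Cauchy--Schwarz. For the third, the coefficients of $D$ are smooth in $\nu$, we have $|E^\nu-E^{\nu'}|\lesssim|\nu-\nu'|^{1/4}|y|^{1/2}$, and $|y|^{1/2}\rho\in L^2$.
\end{proof}

\subsection{The linear flow}

The solution of $\cL v=0$ with $v(0)=g$ is
\[
S(\sigma)g(y)=\big(e^{i(1-e^{-\sigma})\Delta}g\big)(e^{-\sigma/2}y),\qquad\sigma\ge0 .
\]
The second expression for $\ell_\nu$ and scaling give
\begin{equation}\label{eq:ellS}
\ell_1S(\sigma)=\ell_1,\qquad\ell_2S(\sigma)=\ell_{\nu(\sigma)},\qquad\nu(\sigma)=(1-e^{-\sigma}/2)^{-1}\in(1,1+e^{-\sigma}].
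\end{equation}

\begin{lemma}[Convergence to a constant]\label{lem:linear}
For $g\in\Sigma^2$ and $\sigma\ge0$,
\begin{gather}
\|S(\sigma)g-\ell_1g\|_W+\|\jy^{-1/2}(S(\sigma)g-\ell_1g)\|_\infty\lesssim e^{-\sigma/4}\|g\|_{H^2},\label{eq:S1}\\
\|S(\sigma)g\|_4\lesssim e^{\sigma/4}\|g\|_{H^2},\qquad
\|\jy^{1/4}S(\sigma)g\|_\infty\lesssim e^{\sigma/8}\big(\|g\|_{H^2}+\|\jy^{1/2}g\|_2\big).\label{eq:S2}
\end{gather}
\end{lemma}

\begin{proof}
Put $c=e^{-\sigma/2}$ and $h=e^{i(1-c^2)\Delta}g$, and normalize $\|g\|_{H^2}=\|h\|_{H^2}=1$. The Sobolev and Morrey embeddings give
\begin{gather*}
\|\nabla^2[h(c\,\cdot)]\|_2\lesssim c,\qquad\|\nabla[h(c\,\cdot)]\|_4\lesssim c^{1/2},\qquad\|h(c\,\cdot)\|_4\lesssim c^{-1/2},\\
|h(cy)-h(0)|\lesssim(c|y|)^{1/2}.
\end{gather*}
Also $|h(0)-\ell_1g|\lesssim c^{1/2}\int|\xi|^{1/2}|\widehat g|\lesssim c^{1/2}$. Since $\rho^{1/2}\in L^4$ and $\jy^{1/2}\rho\in L^2$, this proves \eqref{eq:S1} and the first part of \eqref{eq:S2}.

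Next, $\frac d{ds}\int\jy|e^{is\Delta}g|^2\le2\|g\|_2\|\nabla g\|_2$, so $\|\jy^{1/2}h\|_2\lesssim1+\|\jy^{1/2}g\|_2$. Agmon's inequality $\|h\|_{L^\infty}^2\lesssim\|h\|_{L^2}\|h\|_{H^2}$ on unit discs gives the same bound for $\|\jy^{1/4}h\|_\infty$. We conclude using $\langle cy\rangle\ge c\jy$.
\end{proof}

\section{Normal forms in self-similar variables}\label{sec:normal}

\subsection{Removing one nonresonant harmonic}

For an integer $j$ we have
\begin{equation}\label{eq:conj}
\cL(E^jg)=E^j(\cL+\Lambda_j)g,\qquad\Lambda_j=j(1+y\cdot\nabla)+i\omega_j|y|^2,\qquad\omega_j=\frac{j(j+1)}4 .
\end{equation}
We call $j$ \emph{nonresonant} if $j\ne0,-1$.

\begin{lemma}[Nonresonant harmonics]\label{lem:harmonic}
Fix a nonresonant $j$, and let $F\in C_\tau\Sigma^2\cap C_\tau^1L^2$. There are $b\in C_\tau\Sigma^2\cap C^1_\tau L^2$ and $r\in C_\tau\Sigma^2$ such that
\[
E^jF=\cL\Big(\frac{E^j\rho F}{i\omega_j}+b\Big)+r
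\]
and, at each time, $\|b\|_{\Sigma^2}\lesssim\|F\|_W$ and $\|r\|_{\Sigma^2}\lesssim\|F\|_W+\|\cL F\|_2$.
\end{lemma}

\begin{proof}
Put $n=j+1$, $\alpha=2j/n$, and
\[
H=\Lambda_j-i\alpha\Delta-1=i\alpha E^{-n/2}\Big(-\Delta+\frac{n^2}{16}|y|^2\Big)E^{n/2}-1 .
\]
Since $H+1$ is skew-adjoint, $H:\Sigma^2\to L^2$ is an isomorphism. Moreover, $g\in L^2$ and $Hg\in L^2$ imply $g\in\Sigma^2$. Let $\cR$ denote any linear combination of $1$, $y\cdot\nabla$ and $\Delta$ with coefficients depending only on $j$.

Set $g=H^{-1}F$ and $g_0=\rho F/(i\omega_j)$. By \eqref{eq:W}, $\|\cR g_0\|_2\lesssim\|F\|_W$. Since $1-|y|^2\rho=\rho$, we have $H(g-g_0)=\cR g_0$. Hence
\[
\|g-g_0\|_{\Sigma^2}+\|\cR g\|_2\lesssim\|F\|_W .
\]
Now $(\cL+\Lambda_j)g=F+G$, where $G=(\cL+i\alpha\Delta+1)g\in L^2$. The commutators $[|y|^2,\Delta]$ and $[y\cdot\nabla,\Delta]$ have the form $\cR$, whereas $[|y|^2,\frac12y\cdot\nabla]=-|y|^2$. Thus $[H,\cL+i\alpha\Delta]=-H+\cR$, and
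\[
HG=(\cL+i\alpha\Delta+1)F-F+\cR g=\cL F+i\alpha\Delta F+\cR g .
\]
It follows that $\|G\|_{\Sigma^2}\lesssim\|F\|_W+\|\cL F\|_2$. By \eqref{eq:conj}, we may take $b=E^j(g-g_0)$ and $r=-E^jG$.
\end{proof}

\subsection{The working decomposition}

Suppose that $\|v\|_\infty+|m|\le d$ on $[0,\bar\tau]$, with $d$ small. Define $w$ pointwise as the small solution of
\begin{equation}\label{eq:w}
v=w+B,\qquad B=-2\lambda_1E\rho w^2-\tfrac23\lambda_2E^{-3}\rho\,\overline w^{\,2}.
\end{equation}
By the implicit function theorem, $w$ is a smooth function of $(v,E\rho,E^{-3}\rho)$, and $|w|\le2|v|$. The functions $E^j\rho$ have bounded derivatives up to order two. Hence $w\in C_\tau\Sigma^2\cap C^1_\tau L^2$ and $\|w\|_{\Sigma^2}\lesssim\|v\|_{\Sigma^2}$. Put
\[
Y(\tau)=\|w(\tau)-m(\tau)\|_W,\qquad q(\tau)=|m(\tau)|^2+d\,Y(\tau).
\]
Let $P(w)$ be a monomial in $w,\overline w$ of degree two, three or four. The chain rule and the inequality $\|\nabla w\|_4^2\lesssim\|w\|_\infty\|\nabla^2w\|_2\lesssim d\,Y$ give
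\begin{equation}\label{eq:P}
\|P(w)-P(m)\|_W\lesssim d\,Y,\qquad\|P(w)\|_W\lesssim q,\qquad\|\cL P(w)\|_2\lesssim d\|\cL w\|_2+q .
\end{equation}
For the last bound we use that $\cL+i\Delta$ is a real vector field.

\begin{proposition}\label{prop:NF}
If $d$ is small enough, then $w=p+b$ with $p,b\in C_\tau\Sigma^2\cap C^1_\tau L^2$ and $r:=\cL p\in C_\tau\Sigma^2$. At each time,
\begin{gather}
\|b\|_{\Sigma^2}+\|r\|_{H^2}+\|B\|_2+|m-\ell_1p|\lesssim q,\label{eq:NF1}\\
\|\jy^{1/2}r\|_2\lesssim q+d^3,\qquad\|r\|_{\Sigma^2}+\|B\|_{\Sigma^2}\lesssim q+\|v\|_2 .\label{eq:NF2}
\end{gather}
\end{proposition}

\begin{proof}
Substituting \eqref{eq:w} into \eqref{eq:v} gives $\cL v=N_2+N_3+N_4$. Here
\[
N_2=-i\lambda_1Ew^2-i\lambda_2E^{-3}\overline w^{\,2},
\]
the term $N_3$ is a linear combination of
\begin{equation}\label{eq:cubic}
E^2\rho w^3,\qquad E^{-2}\rho w\overline w^{\,2},\qquad E^{-4}\rho\,\overline w^{\,3},\qquad\rho|w|^2w,
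\end{equation}
and $N_4$ is a linear combination of terms $E^j\rho^2P(w)$ with $P$ quartic. By \eqref{eq:W} and \eqref{eq:P}, $\|N_3\|_2+\|N_4\|_{\Sigma^2}\lesssim q$.

The function $B$ is the sum of $E^j\rho F/(i\omega_j)$ over the two terms $E^jF$ of $N_2$. Hence \eqref{eq:conj}, \eqref{eq:W} and \eqref{eq:P} give $\|\cL B-N_2\|_2\lesssim q+d\|\cL w\|_2$. Since $\cL w=\cL v-\cL B$ and $d$ is small, we get $\|\cL w\|_2\lesssim q$. Consequently $\|F\|_W+\|\cL F\|_2\lesssim q$, both for $F=P(w)$ and for $F=\rho P(w)$.

Apply Lemma~\ref{lem:harmonic} to the terms of $N_2$ and to the first three terms in \eqref{eq:cubic}. The explicit corrections for $N_2$ add up to $B$. Those for the cubic terms have the form $cE^j\rho^2P(w)$, so they are $O(q)$ in $\Sigma^2$, and we include them in $b$. We obtain
\[
\cL v=\cL(B+b)+r,\qquad r=r_0+c\rho|w|^2w,\qquad\|b\|_{\Sigma^2}+\|r_0\|_{\Sigma^2}\lesssim q .
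\]
Set $p=w-b$. The bounds for $r$ and $B$ follow from \eqref{eq:W}, \eqref{eq:P} and $\jy^{1/2}\rho\in L^2$. Finally, $m-\ell_1p=\ell_1b+\ell_1B=O(q)$ by \eqref{eq:shift} and Lemma~\ref{lem:fresnel}.
\end{proof}

\section{A priori estimates and proof of the main theorems}\label{sec:reduction}

If $\lambda_1\ne0$, we may multiply $u$ by $-i\lambda_1/2$. This replaces $\lambda_1$ by $2i$. In terms of the original coefficients and datum, the new solution has
\begin{equation}\label{eq:normalize}
m(0)=-\frac{\lambda_1}{8\pi}\int u_1\,dx,\qquad Q(a)=a^2+\mu\overline a^{\,2},\qquad|\mu|=\frac{|\lambda_2|}{|\lambda_1|}.
\end{equation}
When $\lambda_2=0$, the equation becomes
\begin{equation}\label{eq:hol}
\partial_tu=i\Delta u+2u^2 .
\end{equation}

\subsection{The analytic lemmas}

Given an upper bound $\varepsilon>0$ for $\|u_1\|_{\Sigma^2}$, we write
\[
\gamma(\tau)=\varepsilon e^{-\tau/5}.
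\]

\begin{lemma}[The mean controls the solution]\label{lem:apriori}
There is $\delta_0\in(0,1)$ with the following property. Let $\|u_1\|_{\Sigma^2}\le\varepsilon\le\delta_0$ and $\bar\tau<\log\Tm$, and suppose that $|m|\le\delta_0$ on $[0,\bar\tau]$. Put $\delta=\varepsilon+\sup_{[0,\bar\tau]}|m|$. Then, for $\tau=\log t\in[0,\bar\tau]$,
\begin{gather}
\|u(t)\|_{H^2}\lesssim\varepsilon,\qquad t\|u(t)\|_\infty\lesssim\delta,\qquad\cN(t)\lesssim\delta+\int_0^\tau|m|^2\,d\sigma,\label{eq:ap1}\\
|v(\tau,0)-m|+\|\rho(v-m)\|_2\lesssim|m|^2+\gamma,\label{eq:ap2}\\
|m'-Q(m)|\lesssim(|m|+\gamma)(|m|^2+\gamma).\label{eq:ap3}
\end{gather}
If $|m|\le\delta_0$ on the whole interval of existence, then $u$ is global and scatters.
\end{lemma}

The next lemma refines \eqref{eq:ap3} once $m$ dominates $\gamma$. Define
\[
\Psi(z)=\frac1z+\beta\log|z|,\qquad z\ne0 .
\]

\begin{lemma}[An almost conserved quantity]\label{lem:clock}
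For $A\ge1$ there are $\delta_A\in(0,\delta_0]$ and $C_A\geq1$ with the following property. Let $\|u_1\|_{\Sigma^2}\le\varepsilon\le\delta_A$ and $0\le\tau_0\le\bar\tau<\log\Tm$. Suppose that $|m|\le\delta_A$ on $[0,\bar\tau]$ and $\gamma(\tau_0)\le A|m(\tau_0)|$. Then, on $[\tau_0,\bar\tau]$, we have $m\ne0$ and
\begin{equation}\label{eq:relative}
|m'-Q(m)|\le C_A|m|^2\big(|m|+e^{-(\tau-\tau_0)/6}\big).
\end{equation}
For equation \eqref{eq:hol} we also have
\begin{equation}\label{eq:clock}
|\Psi(m(\tau))-\Psi(m(\tau_0))+\tau-\tau_0|\le C_A .
\end{equation}
\end{lemma}

The last lemma is the source of blow-up. It assumes no quantitative bound for $|\zeta|>1$.

\begin{lemma}[Rigidity of holomorphic families]\label{lem:rigid}
There are absolute constants $C,\vartheta>0$ with the following property. Let $R\ge2$. Let $U_\zeta\in C([\frac12,\frac32];H^2)$ be solutions of \eqref{eq:hol} that depend holomorphically on $\zeta$ in a neighborhood of $\{|\zeta|\le R\}$. Suppose that $\|U_\zeta\|_{L^\infty_{t,x}}\le\eta\le\frac1{64}$ for $|\zeta|\le1$. Then $\Gamma(\zeta)=(e^{\Delta/2}U_\zeta(1))(0)$ satisfies
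\[
|\Gamma(1)-\Gamma(0)|\le C(\eta^2+R^{-\vartheta}).
\]
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:general}}\label{subsec:general}

By Lemma~\ref{lem:apriori}, it suffices to estimate $m$.

(i) By \eqref{eq:ap3}, $|m'|\lesssim|m|^2+\gamma^2$. With $h=|m(0)|+\varepsilon^2$, a continuity argument gives
\begin{equation}\label{eq:smallmean}
|m(\tau)|\lesssim h\qquad\text{for }0\le\tau\le c/h .
\end{equation}
Since $h\lesssim\varepsilon$, the claim follows from \eqref{eq:ap1}.

(ii) Put $a_\varepsilon(\sigma)=\varepsilon^{-1}m(\sigma/\varepsilon)$ for $\sigma\le s$. As long as $|a_\varepsilon|\le1+\sup_{[0,s]}|a|$, estimate \eqref{eq:ap3} gives
\[
a_\varepsilon(\sigma)=a(0)+\int_0^\sigma Q(a_\varepsilon)+O(\varepsilon).
\]
By Gronwall's inequality and continuity, $a_\varepsilon=a+O(\varepsilon)$ on all of $[0,s]$. Now use \eqref{eq:ap1}, \eqref{eq:ap2} and $v(\tau,0)=tu(t,0)$.

(iii) Use the normalization \eqref{eq:normalize}, with $|\mu|<1$. Nonzero solutions of \eqref{eq:ode} satisfy $\frac d{ds}\Rea(1/a)\le-(1-|\mu|)$. In particular, $s_*=\infty$ if $\Rea a(0)\le0$.

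If $s_*=\infty$, choose $s>0$ with $\Rea(1/a(s))\le-2$. By the proof of (ii), $|m|\le C\varepsilon$ on $[0,s/\varepsilon]$ and $\Rea(1/m(s/\varepsilon))\le-1/\varepsilon$. Apply \eqref{eq:relative} with $\tau_0=0$. For $\tau\ge s/\varepsilon$ it gives $\Rea(1/m)'\le-c:=-(1-|\mu|)/2$ as long as $|m|\le2\varepsilon$. By continuity,
\[
|m(\tau)|\le\big(\varepsilon^{-1}+c(\tau-s/\varepsilon)\big)^{-1}\qquad\text{for all }\tau\ge s/\varepsilon .
\]
Thus $\sup|m|+\int_0^\infty|m|^2\le C\varepsilon$, and Lemma~\ref{lem:apriori} completes the proof.\qed

\medskip
We also verify the claim in Remark~\ref{rem:optimal}. If $e^{-i\alpha}Q(e^{i\alpha})$ is real and nonzero, then \eqref{eq:ode} blows up along one of the rays $\pm e^{i\alpha}\R_+$. The imaginary part of this expression changes sign under $\alpha\mapsto\alpha+\pi$, so it has a zero. This suffices if $|\lambda_1|\ne|\lambda_2|$, since $Q$ then vanishes only at the origin. Otherwise $\mu=e^{2i\alpha}$ in \eqref{eq:normalize}, and $e^{-i\alpha}Q(e^{i\alpha})=2\cos\alpha$ is nonzero unless $\mu=-1$. In that last case $a'=4i\Rea a\,\Ima a$, which has exponentially growing solutions.

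\subsection{Existence and blow-up criteria}

We now consider equation \eqref{eq:hol}. Fix $A\ge1$ and put $K_A=2C_A+3/\delta_A$. Suppose that
\begin{equation}\label{eq:setting}
\|u_1\|_{\Sigma^2}\le\varepsilon\le\delta_A,\qquad\sup_{[0,\tau_0]}|m|<\delta_A,\qquad m(\tau_0)=z,\qquad\gamma(\tau_0)\le A|z|,
\end{equation}
and define
\[
Z(\tau)=\Psi(z)-(\tau-\tau_0).
\]
Since $\beta<1$, we have $|\Psi(m)|\le2/|m|$ for $|m|<1$. Therefore \eqref{eq:clock}, Lemma~\ref{lem:apriori} and a continuity argument yield
\begin{equation}\label{eq:criterion}
|Z|\ge K_A\ \text{on }[\tau_0,\bar\tau]\quad\Longrightarrow\quad\log\Tm>\bar\tau\ \text{ and }\ |m|\le\frac2{|Z|-C_A}<\delta_A\ \text{on }[\tau_0,\bar\tau].
\end{equation}
As $m\Psi(m)\to1$ when $m\to0$, in this situation we also have
\begin{equation}\label{eq:mZ}
m(\tau)Z(\tau)\to1\quad\text{as }|Z(\tau)|\to\infty,
\end{equation}
at a rate depending only on $A$. Since $|Z(\tau)|\ge\Psi(|z|)-(\tau-\tau_0)$, we deduce from \eqref{eq:criterion} that
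\begin{equation}\label{eq:lower}
\log\Tm\ge\tau_0+\Psi(|z|)-K_A .
\end{equation}
The next proposition is a converse to \eqref{eq:lower}.

\begin{proposition}\label{prop:blow}
For $A\ge1$ there are $L\ge1$ and $\varepsilon_A>0$ with the following property. Let $0<h,\varepsilon\le\varepsilon_A$ and $\tau_0\ge0$. Let $u_1^z\in\Sigma^2$ depend holomorphically on $z$ in the disc $|z-h|<Lh^2$. Suppose that the corresponding solutions of \eqref{eq:hol} satisfy \eqref{eq:setting} and $\sup_{[0,\tau_0]}|m|\le\varepsilon_A$. Then some $z$ in this disc satisfies
\[
|z|\le h,\qquad\log\Tm(u_1^z)\le\tau_0+\Psi(h)+L .
\]
\end{proposition}

\begin{proof}
We choose $K\ge K_A$ large, then $R$ large, then $L=3KR$, and finally $\varepsilon_A\le(KR)^{-2}$ small. Define $z(\zeta)$ and $T$ by
\[
\frac1{z(\zeta)}=\frac1h+K(R+\zeta),\qquad\log T=\tau_1:=\tau_0+\Psi(h)+K(R-3).
\]
For $|\zeta|\le R$ we have $|z(\zeta)|\le h$ and $|z(\zeta)-h|\le2KRh^2$. Suppose that the conclusion fails. Then all the corresponding solutions exist beyond time $3T/2$, and the rescaled functions
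\[
U_\zeta(t,x)=Tu^{z(\zeta)}(Tt,\sqrt T x),\qquad\tfrac12\le t\le\tfrac32,
\]
form a holomorphic family of solutions of \eqref{eq:hol} near $\{|\zeta|\le R\}$.

Let $|\zeta|\le1$. Then
\[
Z(\tau)=K(3+\zeta)+\tau_1-\tau+\beta\log(|z(\zeta)|/h),
\]
and the last term has modulus at most $2KRh\le1$. Hence $\Rea Z\ge2K-2\ge K$ for $\tau\le\tau_1+1$. By \eqref{eq:criterion} and \eqref{eq:ap1}, $\|U_\zeta\|_{L^\infty_{t,x}}\le C/K$, with $C$ independent of $K$ and $R$. By \eqref{eq:mZ},
\[
m(\tau_1)=\frac{1+o(1)}{K(3+\zeta)}\qquad\text{as }K\to\infty,
\]
uniformly in the other parameters. Since $U_\zeta(1)=Ev(\tau_1)$, estimate \eqref{eq:ap2} gives
\[
\Gamma(\zeta)=\frac1{2\pi}\int e^{-|y|^2/2}Ev(\tau_1)\,dy=\frac{m(\tau_1)}{1-i/2}+O(K^{-2}).
\]
Thus $|\Gamma(1)-\Gamma(0)|\ge1/(20K)$ for large $K$. Lemma~\ref{lem:rigid} now yields
\[
\frac1{20K}\le C(K^{-2}+R^{-\vartheta}).
\]
This is false if first $K$ and then $R$ are large enough.
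\end{proof}

To pass from a disc of data to its boundary circle, we use the following minimum principle. For equation \eqref{eq:hol}, every $\psi\in\Sigma^2$ and every $h>0$,
\begin{equation}\label{eq:minimum}
\min_{|z|\le h}\Tm(z\psi)=\min_{|z|=h}\Tm(z\psi).
\end{equation}
Both minima exist by lower semicontinuity. Suppose that the left side, call it $T'$, is the smaller one. By compactness, the solutions with $|z|=h$ are then uniformly bounded in $C([1,T'];\Sigma^2)$. For each $t<T'$, the maximum principle in $z$ extends this bound to $|z|\le h$. Hence none of these solutions blows up at $T'$, a contradiction.

\subsection{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:ball}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After the normalization \eqref{eq:normalize}, the data have the form $z\psi$ for a fixed $\psi\in\Sigma^2$, with $m(0)=z=he^{i(\theta-\theta_0)}$ and $h=\kappa\varepsilon$. For small $h$ and $h/2\le|z|\le2h$, condition \eqref{eq:setting} holds with $\tau_0=0$, with the norm bound $2h\|\psi\|_{\Sigma^2}$, and with $A=1+4\|\psi\|_{\Sigma^2}$. By \eqref{eq:lower}, Proposition~\ref{prop:blow} and \eqref{eq:minimum},
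\[
\Psi(h)-K_A\le\log\min_{|z|=h}\Tm(z\psi)\le\Psi(h)+L .
\]
Since $e^{\Psi(h)}=h^\beta e^{1/h}$, this proves (i).

For (ii), write $Z(\tau)=1/z-(\tau+\beta\log(1/h))$. The distance from $1/z$ to $[0,\infty)$ is at least $|\theta-\theta_0|/(\pi h)$. If this is at least $K_A$, then \eqref{eq:criterion} applies for every $\bar\tau$. Lemma~\ref{lem:apriori} gives global existence, decay and scattering. Finally, \eqref{eq:mZ} gives $\tau m(\tau)\to-1$, which is the stated limit.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ball}]
The supremum defining $\kappa_*$ is attained, by weak compactness. Theorem~\ref{thm:main} applied to a maximizer gives the upper bound.

For the lower bound use \eqref{eq:normalize}, and put $h=\kappa_*\varepsilon$, so that $|m(0)|\le h$. If $|m(0)|\ge h/2$, then \eqref{eq:lower} applies with a fixed $A$, and $\Psi(|m(0)|)\ge\Psi(h)$. If $|m(0)|<h/2$, then \eqref{eq:ap3} gives
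\[
|m(\tau)|\le\frac h2+O(h^2)+\int_0^\tau|m|^2
\]
as long as $|m|\le3h$ and $\tau\le3/(2h)$. By comparison with $a'=a^2$, we get $|m|\le2h+O(h^2)$ there. Hence $\log\Tm\ge3/(2h)\ge\Psi(h)$.
\end{proof}

\section{The evolution of the mean}\label{sec:mean}

\subsection{Proof of Lemma~\ref{lem:apriori}}

We first assume that $d$ is a sufficiently small number with
\begin{equation}\label{eq:boot}
\varepsilon+\sup_{[0,\bar\tau]}\big(\|v\|_\infty+|m|+Y\big)\le d .
\end{equation}
Then $q\lesssim d^2$. Proposition~\ref{prop:NF} gives $\|p(0)\|_{\Sigma^2}\lesssim\varepsilon$ and
\begin{equation}\label{eq:duhamel}
p(\tau)=S(\tau)p(0)+\int_0^\tau S(\tau-\sigma)r(\sigma)\,d\sigma .
\end{equation}

\emph{Step 1: the equation for $m$.} Duhamel's formula for \eqref{eq:v}, together with \eqref{eq:ellS} and \eqref{eq:shift}, gives
\begin{equation}\label{eq:mprime}
m'=\ell_1(\cL v)=\frac i2\Big(\lambda_2\overline{\ell_2(v^2)}-\lambda_1\ell_2(v^2)\Big).
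\end{equation}
We have $v-m=(w-m)+B$ and $B=EF_1+E^{-3}F_2$, with $\|F_1\|_{H^2}+\|F_2\|_{H^2}\lesssim q$. We estimate $\ell_2(B^2)$ by $\|B\|_2^2$. For all the other terms we use Lemma~\ref{lem:fresnel} with $\nu\in\{2,3,-1\}$. This gives
\begin{equation}\label{eq:ell2}
\ell_2(v^2)=m^2+2m\,\ell_2(v-m)+O\big((Y+q)^2\big),\qquad|\ell_2(v-m)|\lesssim Y+q .
\end{equation}

\emph{Step 2: the nonconstant part.} Put
\[
X(\tau)=\varepsilon e^{-\tau/4}+\int_0^\tau e^{-(\tau-\sigma)/4}q(\sigma)\,d\sigma .
\]
By \eqref{eq:duhamel}, \eqref{eq:S1} and \eqref{eq:NF1}, we have $Y\lesssim\|p-\ell_1p\|_W+q\lesssim X+q$. Absorbing the term $d\,Y$ in $q$, we get $Y+q\lesssim X+|m|^2$. Together with Step~1, this gives
\[
X'\le-(\tfrac14-Cd)X+C|m|^2,\qquad\big|(|m|^2)'\big|\le Cd\,(X+|m|^2).
\]
For small $d$, the function $X_1=X-10C|m|^2$ therefore satisfies $X_1'\le-X_1/5$. Since $X_1(0)\le\varepsilon$, we conclude that
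\begin{equation}\label{eq:Y}
Y+q\lesssim|m|^2+\gamma .
\end{equation}
Now \eqref{eq:ap3} follows from Step~1. Estimate \eqref{eq:ap2} follows from $v-m=(w-m)+B$ and the Sobolev embedding on the unit disc.

\emph{Step 3: the $L^\infty$ bound.} For any $\sigma_0\in[0,\tau]$, we can rewrite \eqref{eq:duhamel} as
\begin{equation}\label{eq:split}
\begin{aligned}
p(\tau)={}&\ell_1p(\sigma_0)+(S(\tau)-\ell_1)p(0)\\
&+\int_0^{\sigma_0}(S(\tau-\sigma)-\ell_1)r(\sigma)\,d\sigma+\int_{\sigma_0}^\tau S(\tau-\sigma)r(\sigma)\,d\sigma .
\end{aligned}
\end{equation}
Given $y$, take $\sigma_0=\max(0,\tau-2\log\jy)$. The first term is $O(\delta+d^2)$ and the second is $O(\varepsilon)$. By Lemma~\ref{lem:linear}, \eqref{eq:NF1} and \eqref{eq:NF2}, both integrands are $O(d^2e^{-|\sigma-\sigma_0|/8})$ at the point $y$. Since $\|b\|_\infty+\|B\|_\infty\lesssim d^2$, we obtain $\|v\|_\infty\lesssim\delta+d^2$.

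Now take $d$ equal to the left side of \eqref{eq:boot}. This quantity is continuous in $\bar\tau$ and is $O(\varepsilon)$ at $\bar\tau=0$. We have shown that $d\lesssim\delta+d^2$ as long as $d$ is small. If $\delta_0$ is small, a continuity argument gives $d\lesssim\delta$. This justifies \eqref{eq:boot} and proves $t\|u\|_\infty\lesssim\delta$. In particular, no blow-up occurs while $|m|\le\delta_0$.

\emph{Step 4: the $H^2$ bound and scattering.} We have $|m'|\lesssim d(|m|+\gamma)$ and $\frac d{d\tau}\|u\|_2^2\lesssim d\|u\|_2^2$. Hence $|m|+q+\|u\|_2\lesssim\varepsilon t^{1/4}$ and $\|v\|_2\lesssim\varepsilon t^{3/4}$. By \eqref{eq:TH}, \eqref{eq:NF1} and \eqref{eq:NF2},
\[
\|\cT_tr\|_{H^2}+\|\cT_tb\|_{H^2}+\|\cT_tB\|_{H^2}\lesssim\varepsilon e^{-\tau/4}.
\]
Moreover, \eqref{eq:L} gives
\begin{equation}\label{eq:profile}
f=e^{-it\Delta}\cT_t(p+b+B),\qquad\partial_\tau(e^{-it\Delta}\cT_tp)=e^{-it\Delta}\cT_tr .
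\end{equation}
Thus $\|u\|_{H^2}\lesssim\varepsilon$, and $f$ converges in $H^2$ if $|m|\le\delta_0$ for all times.

\emph{Step 5: the $\Z$ bound.} Put $M=\delta+\int_0^\tau|m|^2$. By \eqref{eq:profile}, \eqref{eq:TZ} with $R=1$, and \eqref{eq:Y}, the terms $p$ and $b$ contribute at most $C(\varepsilon+q+\int_0^\tau q)\lesssim M$ to $\|f\|_\Z$. For $B$, apply \eqref{eq:TZ} to $\chi_kB$ with $R=2^k$. Leibniz's rule and \eqref{eq:P} give
\[
\|e^{-it\Delta}\cT_t(\chi_kB)\|_\Z\lesssim n_R^2+R^{-1}q,\qquad n_R=R^{-1/2}\|w\|_{L^4(|y|\le2R)} .
\]
For $R>\sqrt t$ we have $n_R^2\lesssim R^{-1}\|v\|_2\lesssim\varepsilon\sqrt t/R$, and these terms sum to $O(\varepsilon)$. For $R\le\sqrt t$, use \eqref{eq:split} with $\sigma_0=\sigma_R:=\tau-2\log R$. Lemma~\ref{lem:linear}, \eqref{eq:NF1} and \eqref{eq:Y} give
\[
n_R\lesssim|m(\sigma_R)|+\gamma(\sigma_R)+\int_0^\tau e^{-|\sigma-\sigma_R|/4}q(\sigma)\,d\sigma+R^{-1/2}q(\tau).
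\]
The points $\sigma_R\in[0,\tau]$ are spaced $2\log2$ apart. By the one-dimensional Sobolev inequality and Cauchy--Schwarz,
\[
\sum_{R\le\sqrt t}n_R^2\lesssim\delta^2+\int_0^\tau\big(|m|^2+|m'|^2+q^2\big)\lesssim M .
\]
Thus $\|f\|_\Z\lesssim M$, which completes the proof of \eqref{eq:ap1}.\qed

\subsection{Proof of Lemma~\ref{lem:clock}}

In this proof constants may depend on $A$. Equation \eqref{eq:v} is autonomous and $\gamma'=-\gamma/5$, so we may relabel time so that $\tau_0=0$.

As long as $\gamma\le2A|m|$, estimate \eqref{eq:ap3} gives $|m'|\lesssim|m|^2$. If $\delta_A$ is small, then $|m'|\le|m|/30$, and hence $\gamma\le A|m|e^{-\tau/6}$. By continuity, these bounds hold on $[0,\bar\tau]$. With $\eta(\tau)=|m(\tau)|+e^{-\tau/6}$, we obtain \eqref{eq:relative} and
\begin{equation}\label{eq:slow}
Y+q\lesssim|m|\eta,\qquad|m(\tau-\sigma)|\le e^{\sigma/30}|m(\tau)|\quad(0\le\sigma\le\tau).
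\end{equation}

We turn to equation \eqref{eq:hol}, for which $\cL v=2Ev^2$ and $m'=\ell_2(v^2)$. In view of \eqref{eq:ell2}, we need the leading term of $\ell_2(v-m)$. By Duhamel's formula and \eqref{eq:ellS},
\begin{equation}\label{eq:second}
\ell_2(v-m)(\tau)=(\ell_{\nu(\tau)}-\ell_1)v(0)+2\int_0^\tau(\ell_{\nu(\sigma)}-\ell_1)\big(Ev^2(\tau-\sigma)\big)\,d\sigma .
\end{equation}
By Lemma~\ref{lem:fresnel}, \eqref{eq:shift} and \eqref{eq:slow}, the first term is bounded by
\[
Ce^{-\tau/4}(Y+q)(0)\lesssim|m(\tau)|e^{-\tau/20}.
\]
For $\nu\in[1,2]$ write
\[
\ell_\nu(Ev^2)=\frac{\nu}{\nu+1}m^2+G_\nu,\qquad G_\nu=\frac\nu{\nu+1}\ell_{\nu+1}(v^2-m^2).
\]
Since $B$ now contains only the harmonic $E$, the proof of \eqref{eq:ell2} applies to $\ell_{\nu+1}$ and gives $|G_\nu|\lesssim|m|^2\eta$. Also, $v^2-m^2$ is a linear combination of $w^2-m^2$, $E\rho w^3$ and $E^2\rho^2w^4$. Hence \eqref{eq:P} and the last bound in Lemma~\ref{lem:fresnel} give $|G_\nu-G_1|\lesssim|\nu-1|^{1/4}|m|\eta$. The geometric mean of these two estimates is
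\[
|G_{\nu(\sigma)}-G_1|\lesssim e^{-\sigma/8}|m|^{3/2}\eta .
\]
We evaluate this at time $\tau-\sigma$ and use \eqref{eq:slow}. Writing $m=m(\tau)$, we find that its contribution to \eqref{eq:second} is at most
\[
C\int_0^\tau e^{-\sigma/8}\Big(|m|^{5/2}e^{\sigma/12}+|m|^{3/2}e^{\sigma/20}e^{-(\tau-\sigma)/6}\Big)d\sigma\lesssim|m|^{5/2}+|m|e^{-\tau/20}.
\]
The remaining part of \eqref{eq:second} is $\int_0^\tau k(\sigma)m(\tau-\sigma)^2\,d\sigma$, where
\[
k(\sigma)=\frac{2\nu(\sigma)}{\nu(\sigma)+1}-1=\frac{e^{-\sigma}}{4-e^{-\sigma}},\qquad\int_0^\infty k(\sigma)\,d\sigma=\log\frac43=\frac\beta2 .
\]
Since $|m(\tau-\sigma)^2-m^2|\lesssim|m|^3\sigma e^{\sigma/10}$, this part equals $\frac\beta2m^2+O(|m|^3+|m|^2e^{-\tau})$. Inserting these results in \eqref{eq:ell2}, we obtain
\[
m'=m^2+\beta m^3+O\big(|m|^{7/2}+|m|^2e^{-\tau/20}\big).
\]
With a continuous branch of $\log m$, it follows that
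\begin{equation}\label{eq:fatou}
\frac d{d\tau}\Big(\frac1m+\beta\log m\Big)=-(1-\beta m)\frac{m'}{m^2}=-1+O\big(|m|^{3/2}+e^{-\tau/20}\big).
\end{equation}

If $\delta_A$ is small, \eqref{eq:relative} provides $\tau_A$, depending only on $A$, such that $\xi=\Rea(1/m)$ satisfies $\xi'\le-\frac12$ for $\tau\ge\tau_A$. As $|m|\le\min(1,|\xi|^{-1})$, we get $\int_0^{\bar\tau}|m|^{3/2}\lesssim1$. Moreover, $m$ crosses the imaginary axis at most once after $\tau_A$, and $|m'/m|\le1/30$ before. Hence $\arg m(\tau)-\arg m(0)=O(1)$. Integrating \eqref{eq:fatou} proves \eqref{eq:clock}.\qed

\section{Complex time and holomorphic families}\label{sec:complex}

This section proves Lemma~\ref{lem:rigid}. It does not use the preceding estimates.

\subsection{A universal bound}

\begin{lemma}\label{lem:universal}
Let $\mathbb B\subset\CC^3$ be a closed ball of radius $1/10$. Let $U(t,x)$ be holomorphic near $\mathbb B$ and satisfy \eqref{eq:hol} there. Then the value of $U$ at the center of $\mathbb B$ is bounded by an absolute constant.
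\end{lemma}

\begin{proof}
Let $D(P)$ be the distance from $P\in\mathbb B$ to $\partial\mathbb B$, and let $P_0$ maximize $D^2|U|$. We may assume that the maximum is positive. Then $|U|\le4|U(P_0)|$ on the ball of radius $D(P_0)/2$ about $P_0$. Since $D\le1$, the equation and Cauchy's inequalities give
\[
2|U(P_0)|^2\le|\partial_tU(P_0)|+|\Delta U(P_0)|\le CD(P_0)^{-2}|U(P_0)| .
\]
Thus $D^2|U|\le C$ on $\mathbb B$.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:rigid}}

Let $\Omega=\{a-is:\frac12<a<\frac32,\ 0<s<1\}$. This is a square with center $t_*=1-i/2$.

\emph{Step 1: extension of the small solutions.} Let $|\zeta|<1$ and $a\in[\frac12,\frac32]$. Following a standard device for spatial analyticity (cf.\ \cite{GK}), we introduce $\xi\in\CC^2$ with $|\Ima\xi|<1$ and solve
\[
\partial_sV=\Delta V+\xi\cdot\nabla V-2iV^2,\qquad V|_{s=0}=U_\zeta(a),\qquad0\le s\le1 .
\]
The kernel of the linear part is the heat kernel evaluated at $x+s\xi$. Its $L^1$ norm is $e^{s|\Ima\xi|^2/4}\le2$. Since $\eta\le1/64$, the Picard iterates converge uniformly to a solution $V_\xi$ with $|V_\xi|\le4\eta$. This solution is continuous in all variables and holomorphic in $(\zeta,\xi)$. For real $\xi$, uniqueness gives $V_\xi(s,x)=V_0(s,x+s\xi)$. Define
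\[
U_\zeta(a-is,x)=V_0(s,x).
\]
The formula $V_{x/s}(s,0)$ extends this function holomorphically to $|\Ima x|<s$, with modulus at most $1$. By Duhamel's formula,
\begin{equation}\label{eq:Gamma}
U_\zeta(t_*,0)=\Gamma(\zeta)+O(\eta^2).
\end{equation}

We next check holomorphy in $t=a-is$. By persistence of regularity, $V_0$ is continuous in $(a,s)$ with values in $H^2$. Its difference quotients in $a$ and in $s$ solve linear heat equations whose potentials converge uniformly and whose initial data converge in $L^2$. Hence $V_0$ is $C^1$ with values in $L^2$, and both $\partial_aV_0$ and $i\partial_sV_0$ solve
\[
\partial_sg=\Delta g-4iV_0g,\qquad g|_{s=0}=i\Delta U_\zeta(a)+2U_\zeta(a)^2 .
\]
They therefore coincide, which is the Cauchy--Riemann equation in $t$. For each small closed contour in $\Omega$, the integral $\oint U_\zeta(t,x)\,dt$ thus vanishes for real $x$. By analytic continuation it also vanishes for complex $x$. It follows that $U_\zeta(t,x)$ is holomorphic, and solves \eqref{eq:hol}, in the region $t\in\Omega$, $|\Ima x|<|\Ima t|$.

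\emph{Step 2: enlarging the parameter disc.} Expand $U_\zeta=\sum_{n\ge0}\zeta^nU^{(n)}$ for $|\zeta|<1$. By Cauchy's inequalities, $|U^{(n)}|\le1$ wherever $U_\zeta$ was defined in Step~1. For real $t\in[\frac12,\frac32]$ and real $x$, the hypothesis gives $|U^{(n)}|\le MR^{-n}$ for some finite $M\ge1$. The size of $M$ will play no role.

We use the two-constants theorem \cite[Section~4.3]{Ransford} in the following form. Let $g$ be holomorphic in $\Omega$ and continuous on $\overline\Omega$, with $|g|\le1$ everywhere and $|g|\le c$ on the top side. Then $|g(t)|\le c^{\omega(t)}$, where $\omega(t)\in(0,1)$ is the harmonic measure of that side. Let $2\vartheta>0$ be the minimum of $\omega$ on $|t-t_*|\le\frac14$. We obtain
\[
|U^{(n)}(t,x)|\le MR^{-2\vartheta n}\qquad\text{for }|t-t_*|<\tfrac14,\ x\in\R^2 .
\]
For these $t$ we have $|\Ima t|>\frac14$. Apply the three lines theorem to $\sigma\mapsto U^{(n)}(t,x+\sigma e)$ on $0\le\Ima\sigma\le\frac14$, where $x$ is real and $e$ is a real unit vector. This gives
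\[
|U^{(n)}(t,x)|\le MR^{-\vartheta n}\qquad\text{for }|t-t_*|<\tfrac14,\ |\Ima x|<\tfrac18 .
\]
On this set the series therefore converges locally uniformly for $|\zeta|<R^\vartheta$. Its sum solves \eqref{eq:hol}, by analytic continuation in $\zeta$.

\emph{Step 3: conclusion.} The last set contains the closed ball of radius $1/10$ about $(t_*,0)$. By Lemma~\ref{lem:universal}, $|U_\zeta(t_*,0)|\le C$ for all $|\zeta|<R^\vartheta$, with $C$ independent of $M$. The Schwarz lemma gives
\[
|U_\zeta(t_*,0)-U_0(t_*,0)|\le2CR^{-\vartheta}\qquad\text{for }|\zeta|<1 .
\]
Combining this with \eqref{eq:Gamma} and letting $\zeta\to1$ proves the lemma.\qed

\appendix

\section{Data with zero mean}\label{app:zero}

If $\int\varphi\,dx=0$, the nonlinearity itself creates a mean of size $O(\varepsilon^2)$. A similar effect for the heat equation is studied in \cite{Torebek}. For such $\varphi\in\Sigma^2$, put
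\[
J(\varphi)=\int_{\R^2}\frac{\widehat\varphi(\xi)\widehat\varphi(-\xi)}{|\xi|^2}\,d\xi .
\]
The integral converges absolutely, because $\widehat\varphi\in L^2$ is H\"older continuous and vanishes at the origin. It is positive if $\varphi$ is real and nonzero.

\begin{theorem}
Let $\lambda_1\ne0$ and $\lambda_2=0$. If $\varphi\in\Sigma^2$, $\int\varphi\,dx=0$ and $J(\varphi)\ne0$, then
\[
\lim_{\varepsilon\to0}\varepsilon^2\log\min_{\theta\in\R}\Tm(\varepsilon e^{i\theta}\varphi)=\frac{16\pi}{|\lambda_1|^2|J(\varphi)|}.
\]
\end{theorem}

\begin{proof}
We may consider \eqref{eq:hol}, for which the claimed limit is $4\pi/|J|$. Let $m(\alpha,\tau)$ be the mean \eqref{eq:m} of the solution with datum $\alpha\varphi$. For $\tau\ge1$, \eqref{eq:smallmean} shows that $m(\alpha,\tau)$ is holomorphic and $O(|\alpha|^2)$ on a disc $|\alpha|\le c\tau^{-1/2}$. By the Schwarz lemma,
\[
m(\alpha,\tau)=\alpha^2\big(m_2(\tau)+O(|\alpha|\tau^{1/2})\big).
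\]
The coefficient $m_2$ is given by the second Picard iterate:
\[
m_2(\tau)=\frac1{2\pi i}\int_0^{t-1}\!\!\int(e^{is\Delta}\varphi)^2\,dx\,ds
=-\frac1{4\pi}\int\big(1-e^{-2i(t-1)|\xi|^2}\big)\frac{\widehat\varphi(\xi)\widehat\varphi(-\xi)}{|\xi|^2}\,d\xi .
\]
It tends to $-J/(4\pi)$ by the Riemann--Lebesgue lemma. Take $\tau_0=5\log(1/\varepsilon)$. Then
\[
F_\varepsilon(\zeta):=\varepsilon^{-2}m(\varepsilon\zeta,\tau_0)\longrightarrow-\frac{J}{4\pi}\zeta^2\qquad\text{uniformly for }|\zeta|\le1 .
\]
Moreover, $\gamma(\tau_0)=O(\varepsilon^2)$ and $\sup_{[0,\tau_0]}|m|=O(\varepsilon^2)$.

For $|\zeta|=1$, condition \eqref{eq:setting} therefore holds with a fixed $A$. By \eqref{eq:lower}, the lower limit in the theorem is at least $4\pi/|J|$.

Conversely, fix $0<b<|J|/(4\pi)$. By Rouch\'e's theorem, for small $\varepsilon$ the function $F_\varepsilon$ has a holomorphic right inverse on a fixed neighborhood of $b$, with values in the unit disc. Apply Proposition~\ref{prop:blow} with $h=b\varepsilon^2$ to the data $u_1^z=\varepsilon F_\varepsilon^{-1}(z/\varepsilon^2)\varphi$. Together with \eqref{eq:minimum}, it shows that the upper limit is at most $1/b$. Letting $b\to|J|/(4\pi)$ completes the proof.
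\end{proof}

\end{document}
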